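\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{conj}[subsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\numberwithin{equation}{section}
\def\AA{\mathbf A}\def\CC{\mathbf C}\def\FF{\mathbf F}\def\NN{\mathbf N}
\def\QQ{\mathbf Q}\def\RR{\mathbf R}\def\ZZ{\mathbf Z}
\def\cA{\mathcal A}\def\cC{\mathcal C}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cG{\mathcal G}\def\cH{\mathcal H}\def\cK{\mathcal K}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cO{\mathcal O}\def\cS{\mathcal S}
\def\fb{\mathfrak b}\def\sF{\mathsf F}\def\sQ{\mathsf Q}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\tr}{tr}

\begin{document}

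\title[Igusa's conjecture to all orders]{Igusa's conjecture on exponential sums to all orders of the asymptotic expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a fixed prime $p$, the exponential sum modulo $p^m$ of a polynomial $f$ has a finite asymptotic expansion in $m$, governed by the poles of Igusa's local zeta functions. We prove that every coefficient of this expansion is bounded independently of $p$. There is no hypothesis on $f$, and the sum may be localized along any subvariety. For the leading term we obtain Igusa's conjecture with the motivic oscillation index as exponent and with the exact power of $m$; in particular the flaw of $f$ is zero. The other terms give asymptotic formulas to every order, with errors uniform in $p$ and $m$. The proof applies Smith theory to jet spaces at colliding points.
\end{abstract}

\maketitle

\section{Introduction}

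For a nonconstant polynomial $f$ over $\ZZ$ in $n$ variables and a prime $p$, put
$$
E_f(p^m):=\frac1{p^{mn}}\sum_{x\in(\ZZ/p^m\ZZ)^n}\exp\Big(2\pi i\frac{f(x)}{p^m}\Big).
$$
By work of Igusa \cite{Ig}, see also \cite[Proposition 2.7]{DV}, for fixed $p$ and large $m$ there is a finite expansion
\begin{equation}\label{intro}
E_f(p^m)=\sum_{b,\sigma,j}a_{b,\sigma,j}(p,m)\,\exp\Big(2\pi i\frac b{p^m}\Big)\,m^j\,p^{-\sigma m}.
\end{equation}
Here $b$ runs over the critical values of $f$ in $\ZZ_p$, $\sigma$ runs over a finite set of positive rational numbers, $0\le j<n$, and the coefficients are periodic in $m$. The numbers $-\sigma$ are real parts of poles of local zeta functions. We study how the coefficients depend on $p$. For the dominant terms this is the subject of the following conjecture, where $\alpha_f$ is the motivic oscillation index of \cite{Cl}, recalled below.

\begin{conj}[\cite{Ig}, \cite{Cl}, \cite{CMN}]\label{conj}
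There is a constant $C$ such that
$$|E_f(p^m)|\le C\,m^{n-1}p^{\alpha_fm}$$
for all large $p$ and all $m\ge2$, and also for $m=1$ if $f$ is homogeneous.
\end{conj}

Igusa stated this for homogeneous $f$, with an exponent $\alpha(\pi)\ge\alpha_f$ read off from a resolution $\pi$. Cluckers \cite[Theorem 6.1]{Cl} proved the case $m=2$, and the case $m=1$ for homogeneous $f$. For all $m$, results are known for nondegenerate polynomials \cite{DS,Cl2,CaN}, for non-rational singularities \cite{CMN}, for $n\le3$ \cite{NV}, and for weighted homogeneous isolated singularities under a condition on the degree \cite{NY}. The closest general result is due to Nguyen \cite[Theorem B]{Ng}. For rational singularities he obtains the bound
$$C\,m^{n-1}p^{-\sigma m}\cdot p^{\sigma-1/2},$$
where $\sigma$ is the smallest exponent that occurs in (\ref{intro}). The conjecture asks to remove the last factor.

\subsection*{}
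We prove in Theorem \ref{main} that, for every $f$,
$$
|a_{b,\sigma,j}(p,m)|\le C\qquad\text{for all }b,\sigma,j,
$$
with $C$ independent of $p$ and $m$. This goes beyond Conjecture \ref{conj} in three ways.

\begin{quote}
1) All poles are controlled, not only the dominant ones. For any $\sigma$, dropping the terms of (\ref{intro}) with exponent at least $\sigma$ produces an error $O(m^{n-1}p^{-\sigma m})$, uniformly in large $p$ and in $m\ge2$.

2) The factor $m^{n-1}$ in the conjecture can be replaced by the power of $m$ that actually occurs in the dominant term, as suggested in \cite{Ng}.

3) The same holds for sums localized along a subvariety, over all local fields of large residue characteristic.
\end{quote}

\subsection*{}
The theorem follows from a bound for certain finite differences of the sequence $E_f(p^m)$, Proposition \ref{key}. We realize these differences as traces on a complex of Koszul type, obtained by letting points of contact of an arc move away from the origin. A resolution of singularities bounds the degrees of this complex, but with a loss corresponding to the factor $p^\sigma$. To remove the loss we pass to a cyclic cover of large prime degree $\ell$ and use Smith theory. At the branch point we place an auxiliary complex whose degrees are bounded \emph{from below}, and this recovers exactly the missing amount.

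Several tools are borrowed. The description of contact loci comes from \cite{DL,ELM}, and their filtration by a relatively ample divisor from \cite{BBLN}. Jets at colliding points form the factorization structure studied in \cite{KV}. The combination of an $\ell$-fold collision with Smith theory is modelled on work of Seidel \cite{Se} and Shelukhin--Zhao \cite{SZ} in Floer theory, and of Lonergan \cite{Lo} on Coulomb branches. Our cycles $\Theta_i$ play a role similar to that of the divisor classes in the finiteness theorem of \cite{Po}.

\subsection*{Some notation}
Let $k$ be a number field and $f\in k[x_1,\dots,x_n]$ nonconstant. Write $\cC_{k,M}$ for the collection of non-archimedean local fields that are algebras over $\cO_k$ and have residue characteristic $>M$. We always take $M$ so large that the objects considered make sense over the valuation ring $\cO_K$ of each $K\in\cC_{k,M}$. Let $\varpi$ be a uniformizer of $K$, $\FF_q$ the residue field, $v$ the valuation and $|y|=q^{-v(y)}$. Let $\psi_K$ be an additive character that is trivial on $\cO_K$ and nontrivial on $\varpi^{-1}\cO_K$. For a locally closed subvariety $Z\subset\AA^n_k$ put
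$$
E^Z_{f,K}(y):=\int_{\{x\in\cO_K^n\,\mid\,\bar x\in Z(\FF_q)\}}\psi_K(yf(x))\,|dx|,
$$
and omit $Z$ when $Z=\AA^n_k$. The \emph{critical values of $f$ in $K$} are the roots in $K$ of the monic squarefree polynomial over $k$ whose complex roots are the critical values of $f$.

Following \cite{Cl}, $\alpha_{f,K}$ is the infimum of the $\alpha$ such that $\int\varphi(x)\psi_K(yf(x))|dx|=O(|y|^\alpha)$ as $|y|\to\infty$, for every Schwartz--Bruhat function $\varphi$. The index $\alpha_f$ is the limit, as $M\to\infty$, of the supremum of $\alpha_{f,K}$ over the $K\in\cC_{k,M}$ of characteristic zero. By \cite[Corollary 3.4]{Cl},
\begin{equation}\label{alphas}
\alpha_{f,K}\le\alpha_f\le\alpha(\pi)\qquad\text{for }K\in\cC_{k,M},\ M\text{ large.}
\end{equation}

\section{Denef's formula and finite differences}\label{sec:denef}

Until the end of Section \ref{sec:galois}, $Z$ is a closed subvariety of $f^{-1}(0)$. Let $\pi:Y\to\AA^n_k$ be the functorial principalization of $(f)$, see \cite[Chapter 3]{Ko}. It is projective and is an isomorphism over $f\ne0$. Write
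$$
{\rm div}(f\circ\pi)=\sum_{i\in I}N_iD_i,\qquad {\rm div}(\pi^*dx)=\sum_{i\in I}(\nu_i-1)D_i,
$$
where the $D_i$ are smooth divisors over $k$ with normal crossings and $N_i,\nu_i\ge1$. If $f$ is homogeneous, scalar multiplication lifts to $Y$ and preserves each $D_i$. For $S\subset I$ put $N_S=\sum_{i\in S}N_i$ and $\nu_S=\sum_{i\in S}\nu_i$, and let $D_S^\circ$ be the set of points lying on $D_i$ exactly for $i\in S$. Put $\Sigma=\{\nu_i/N_i\mid i\in I\}$. For $m\ge1$ consider the varieties of jets
$$
X_m(z):=\{x(t)\bmod t^m\mid x(0)\in Z,\ f(x(t))\equiv zt^{m-1}\bmod t^m\}.
$$
Given $K$ and a unit $u\in\cO_K^\times$, write $E_m:=E^Z_{f,K}(u\varpi^{-m})$, and let $\bar\psi$ be the character of $\FF_q$ induced by $z\mapsto\psi_K(uz/\varpi)$. The next lemma is a form of Denef's formula \cite{D1,D2}.

\begin{lem}\label{denef}
For $M$ large and $K\in\cC_{k,M}$ the following hold.
\begin{enumerate}
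\item[(i)] $E_m=q^{-nm}\sum_{z\in\FF_q}\bar\psi(z)\,\#X_m(z)(\FF_q)$ for all $m\ge1$.
\item[(ii)] The series $\sum_{m\ge1}E_mT^m$ is rational of degree at most $1$. It has denominator $\prod_{i\in I}(1-q^{-\nu_i}T^{N_i})$, and its poles have order at most $n$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $M>\max N_i$ such that $\pi$ has good reduction. Consider a point of $D_S^\circ(\FF_q)$ above $Z$, so that $S\ne\emptyset$. On its residue polydisc there are coordinates $w_i$ in which $f\circ\pi=\epsilon\prod_{i\in S}w_i^{N_i}$, with $\epsilon$ a constant unit, and $|\pi^*dx|=\prod_{i\in S}|w_i|^{\nu_i-1}|dw|$. Fix the valuations $\kappa_i=v(w_i)$ for $i\in S$. If $\kappa\cdot N\le m-2$, averaging one $w_i$ over $1+\varpi\cO_K$ shows that the contribution is zero. Hence
$$
E_m=q^{-n}\sum_{S}\ \sum_{\kappa\in\ZZ_{>0}^S}q^{-\kappa\cdot\nu}\big(g_S\,\mathbf 1_{\kappa\cdot N\ge m}+h_S\,\mathbf 1_{\kappa\cdot N=m-1}\big).
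$$
Here $g_S$ is the number of pairs consisting of such a point and an element $\xi\in(\FF_q^\times)^S$, and $h_S$ is the sum of $\bar\psi(\bar\epsilon\prod\xi_i^{N_i})$ over these pairs. This expression is the same for $K$ and for $\FF_q((t))$. For the latter field, the vanishing just noted gives (i).

Put $G_S(T)=\prod_{i\in S}q^{-\nu_i}T^{N_i}/(1-q^{-\nu_i}T^{N_i})$. The series in (ii) equals
$$
q^{-n}\sum_S\Big(g_S\,T\,\frac{G_S(1)-G_S(T)}{1-T}+h_S\,T\,G_S(T)\Big),
$$
and only sets with $|S|\le n$ contribute.
\end{proof}

By partial fractions,
\begin{equation}\label{quasi}
E_m=\sum_{\sigma\in\Sigma}P_\sigma(m)\,q^{-\sigma m}\qquad(m\ge2),
\end{equation}
where $P_\sigma$ is a polynomial of degree $<n$ on each residue class modulo ${\rm lcm}(N_i)$. The $P_\sigma$ are uniquely determined by the sequence $E_m$.

For $\sigma\in\Sigma$ put
$$
\phi_i=\nu_i-\sigma N_i,\qquad I_-=\{i\mid\phi_i<0\},\qquad I_+=\{i\mid\phi_i\ge0\}\neq\emptyset,
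$$
and abbreviate $N_\pm=N_{I_\pm}$ and $\nu_\pm=\nu_{I_\pm}$. Sections \ref{sec:moving}--\ref{sec:galois} prove the following estimate.

\begin{prop}\label{key}
Let $f$ be homogeneous and $Z\subset f^{-1}(0)$ closed. Fix $\sigma\in\Sigma$ and $m\ge N_-+2$, and put
$$
A:=\sigma m+\sum_{i\in I_-}\phi_i=\sigma(m-N_-)+\nu_-.
$$
There are $C$ and $M$ such that, for all $K\in\cC_{k,M}$ and all units $u$,
$$
\Big|\sum_{S\subset I_-}(-1)^{|S|}q^{-\nu_S}E_{m-N_S}\Big|\le C\,q^{-A}.
$$
\end{prop}

The variety $Z$ need not be a cone. For this reason the homogeneity of $f$ will be no restriction.

\section{A lemma on contact loci with moving points}\label{sec:moving}

Keep the data of Proposition \ref{key}. In this section and the next we work over $\CC$, with semi-algebraically constructible sheaves over a field $\Lambda$. Derived categories are regarded as symmetric monoidal $\infty$-categories, so that finite colimits and the cyclic action on a tensor power are functorial. For $U$ locally closed, $\cF_U$ is the restriction of $\cF$ to $U$, extended by zero. We often use that a constant sheaf on a closed ray has $R\Gamma_c=0$.

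We adopt the following \emph{normalization}. A direct image with compact supports along a complex vector space of polynomials or jets, of dimension $D$, is always shifted by $[2D]$. Thus free coordinates can be added or dropped, and the constant sheaf on a subset of complex codimension $a$ contributes only in degrees $\le-2a$.

\subsection{Contact vectors}\label{contact}
The map $\pi$ is the blowing up of an ideal $\fb=(b_0,\dots,b_h)$ that vanishes only on $f=0$. After multiplying $\fb$ by $f$, we have $\fb\cO_Y=\cO_Y(-\sum\beta_iD_i)$ with all $\beta_i\ge1$. A holomorphic germ $x(s)$ at $s_0$ with $f(x)\not\equiv0$ has the lift
$$\tilde x=(x,[b_0(x):\dots:b_h(x)])$$
to $Y$. Its \emph{contact vector} $\kappa\in\NN^I$ at $s_0$ lists the intersection numbers of $\tilde x$ with the $D_i$. So $\ord f(x)=\kappa\cdot N$ and $\ord\fb(x)=\kappa\cdot\beta$. Let $e_i$ be the standard basis vectors of $\NN^I$, and put $e_S=\sum_{i\in S}e_i$ and $\beta_S=e_S\cdot\beta$. Fix integers $H$ and $L$ with
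\begin{equation}\label{HL}
\begin{gathered}
H\ge(m+N_I)\max_i\beta_i,\qquad L>H\max_i\nu_i,\\
\lct(\fb)\,(H-\beta_I)\ge A+\nu_++|I|.
\end{gathered}
\end{equation}

We use the following version of \cite[Lemma 3.4]{DL}. Let $\Pi(s)$ be a monic polynomial and $\gamma$ a holomorphic map to $Y$, defined near the zeros of $\Pi$. Suppose that at each zero both $\fb(\pi\gamma)$ and $\det d\pi(\gamma)$ vanish to lower order than $\Pi$. Then, in local coordinates on $Y$,
\begin{equation}\label{taylor}
\tilde x\equiv\gamma\bmod\Pi\iff x\equiv\pi(\gamma)+\Pi\,d\pi(\gamma)\,\xi\bmod\Pi^2\ \text{ for some }\xi.
\end{equation}
One implication is Taylor's formula. For the other, the formula for $\tilde x$ shows that $x\bmod\Pi^2$ determines $\tilde x\bmod\Pi$. The right side of (\ref{taylor}) describes an affine space of dimension $n\deg\Pi-\sum\ord\det d\pi(\gamma)$, the sum being over the zeros of $\Pi$.

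Take $\Pi=s^{L'}$ with $L'>\kappa\cdot\beta,\ \kappa\cdot\nu$. It follows that the jets modulo $s^{2L'}$ with contact vector $\kappa$ form a manifold of codimension $\kappa\cdot\nu$, if there are any. This manifold is open and closed in $\{\ord\fb=\kappa\cdot\beta\}$. Indeed, on that set the lift modulo $\Pi$ is continuous, each $\kappa_j$ is upper semicontinuous, and $\kappa\cdot\beta$ is constant.

The \emph{initial data} of such a jet are the point $\tilde x(0)$ and the leading coefficients of $w_j(\tilde x)$ for $\kappa_j>0$, where $w_j$ is a local equation of $D_j$. They range over a variety of dimension $n$. By (\ref{taylor}), the jets with given initial data form an affine bundle over an affine space, that is, a \emph{cell}, of codimension $\kappa\cdot\nu+n$.

Let $\Theta_i\subset(\CC[s]/s^{2L})^n$ be the closure of the set of jets with contact vector $e_i$. It is a cone of pure codimension $\nu_i$, defined over $k$ and invariant under changes of the local parameter. On $\Theta_i$ we have $\ord f\ge N_i$ and $\ord\fb\ge\beta_i$, and $\ord\fb=\beta_i$ holds exactly when the contact vector is $e_i$.

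For a pure-dimensional variety $\Theta$, let $\cD_\Theta$ be its dualizing complex shifted by $[-2\dim\Theta]$. It lies in degrees $\ge0$. The fundamental class is a map $\Lambda\to\cD_\Theta$, which is an isomorphism on the smooth locus. The compactly supported cohomology of $\cD_\Theta$ is the ordinary homology of $\Theta$, suitably shifted. As $\Theta_i$ is contractible, our normalization gives
\begin{equation}\label{cone}
R\Gamma_c(\cD_{\Theta_i})=\Lambda[2\nu_i].
\end{equation}

\subsection{Moving points}\label{moving}
Choose distinct closed rays $R_i\subset\CC$ from $0$, pointing into the open left half-plane for $i\in I_-$ and into the open right half-plane for $i\in I_+$. For $J\subset I$ let $B_J=\prod_{i\in J}R_i$, and for $c\in B_J$ let $S(c)=\{i\mid c_i\neq0\}$.

Let $\ell\ge1$, and let $V$ be the space of $x\in\CC[s]^n$ of degree less than a fixed number, which is at least $2\ell L(|J|+1)$. On $U_i=\{c_i\ne0\}\subset V\times B_J$, pull back $\cD_{\Theta_i}$ by the jet of $x$ at each of the $\ell$ roots of $s^\ell=c_i$, and let $\cD_{i,\ell}$ be the tensor product of these $\ell$ complexes. Define
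$$
\cG_{i,\ell}:=\text{the pushout of }\ \Lambda\leftarrow\Lambda_{U_i}\to(\cD_{i,\ell})_{U_i},
\qquad\cG_{J,\ell}:=\bigotimes_{i\in J}\cG_{i,\ell}.
$$
Thus $\cG_{i,\ell}$ is $\Lambda$ where $c_i=0$ and is $\cD_{i,\ell}$ elsewhere. The complex $\cG_{J,\ell}$ is supported on the closed set $\cS$ where, for all $i\in S(c)$, the jets of $x$ at the roots of $s^\ell=c_i$ lie in $\Theta_i$.

For $(x,c)\in\cS$ put $\delta(x,c)=\ord_0\fb(x)+\ell\beta_{S(c)}$. When $\delta$ is finite, define the \emph{total contact vector} $\kappa(x,c)$ as the contact vector at $0$ plus $\ell e_{S(c)}$, so that $\delta=\kappa\cdot\beta$. Let $\lambda(x,c)\in\CC^\times$ be the lowest nonzero coefficient of the polynomial $f(x)/\prod_{i\in S(c)}(s^\ell-c_i)^{N_i}$.

\begin{lem}\label{usc}
The function $\delta$ is upper semicontinuous on $\cS$. On each finite level set of $\delta$, the total contact vector is locally constant, and the lift $\tilde x$ near $s=0$ varies continuously.
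\end{lem}

\begin{proof}
Let $(x',c')$ run through a sequence tending to $(x,c)$, with $S'=S(c')$ constant and $\delta(x',c')\ge\delta_0$. Then $\fb(x')$ is divisible by
$$
s^{\max(0,\,\delta_0-\ell\beta_{S'})}\prod_{i\in S'\setminus S(c)}(s^\ell-c_i')^{\beta_i}.
$$
Passing to the limit gives $\delta(x,c)\ge\delta_0$.

Suppose that $\delta(x',c')=\delta(x,c)=\delta_0$. Then the quotients of the $b_j(x')$ by this polynomial eventually have no common zero on a fixed small disc around $0$. Hence $\tilde x'\to\tilde x$ uniformly on the disc. Moreover, away from $0$ the ideal $\fb(x')$ vanishes in the disc only at the roots of $s^\ell=c_i'$ with $i\in S'\setminus S(c)$, and to order exactly $\beta_i$. The contact vector there is therefore $e_i$. By Hurwitz's theorem the total intersection number with each $D_j$ in the disc is preserved in the limit. So $\kappa(x',c')=\kappa(x,c)$ eventually.
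\end{proof}

\begin{lem}\label{pieces}
Let $\kappa\cdot\beta\le\ell H$, and let $\Omega\subset\CC^n\times\CC^\times$ be locally closed and semi-algebraic. Consider the \emph{piece} of $\cS$ where the total contact vector is $\kappa$ and $(x(0),\lambda)\in\Omega$. Let $\cF$ be the direct image on $B_J$, with compact supports, of the restriction of $\cG_{J,\ell}$ to this piece.
\begin{enumerate}
\item[(i)] The stalks of $\cF$ lie in degrees between $-2\kappa\cdot\nu-2n$ and $-2\kappa\cdot\nu$.
\item[(ii)] If $i\in J$ and $\kappa_i>\ell$, then $R\Gamma_c$ of $\cF$ vanishes on every ray obtained by fixing the $c_j$ with $j\ne i$.
\end{enumerate}
\end{lem}

\begin{proof}
Jets at distinct points are independent, by the Chinese remainder theorem. The condition involving $\Omega$ depends only on $c$ and the initial data at $0$. So (i) follows from (\ref{cone}), the K\"unneth formula, and the decomposition into cells in \ref{contact}.

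For (ii), fix the $c_j$ with $j\neq i$, and write $c$ for $c_i$. The jets at the roots of $s^\ell=c_j\ne0$ split off and contribute a constant shift. Subtract $\ell e_j$ from $\kappa$ for each of these $j$, and call the result $\kappa'$. Put
$$
\Delta_j=s^{\kappa'_j}\ \ (j\neq i),\qquad\Delta_i=s^{\kappa'_i-\ell}(s^\ell-c),\qquad\Pi_c=(s^\ell(s^\ell-c))^L.
$$
Since $\kappa_i'>\ell$, the point $P=\tilde x(0)$ lies on $D_j$ exactly when $\kappa'_j>0$, whether or not $c=0$. By Lemma \ref{usc}, $P$ is continuous. For fixed $P$, take coordinates $w$ centered at $P$ that include equations $w_j$ of these $D_j$. Then the numbers $u_j=(w_j(\tilde x)/\Delta_j)(0)$ are continuous as well. The data $P$ and $(u_j)$ determine $x(0)$ and $\lambda$, independently of $c$. By base change we may therefore fix them.

Let $T$ be the resulting space of pairs $(x\bmod\Pi_c^2,c)$. It suffices to show that the direct image of $\cG_{i,\ell}$ under $T\to R_i$ is constant. The fiber $T_0$ is a cell. Over $c\ne0$, the space $T$ is the product of a bundle of cells with $\Theta_i^\ell$. All fibers have the same dimension. Thus the direct image is concentrated in one degree, has one-dimensional stalks, and is constant on $c\neq0$. By the homological description of (\ref{cone}), each stalk is generated by the compactly supported orientation class of any ball in the smooth locus of the fiber.

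It remains to find an open subset of $T$ that is a bundle of such balls over a neighborhood of $c=0$. Near a point of $T_0$, the class $\gamma=w(\tilde x)\bmod\Pi_c$ depends continuously on $(x,c)$. It satisfies
$$
\gamma_j\equiv u_j\Delta_j\bmod s\Delta_j\qquad(\kappa_j'>0),
$$
and its other coordinates vanish at $s=0$. These equations define an affine bundle over $R_i$. Conversely, represent a nearby point $(\gamma,c)$ of this bundle by polynomials of degree $<\deg\Pi_c$. They map a fixed small disc into the chart, and $\gamma_j/\Delta_j$ has no zero on that disc. So $\gamma$ has the required contact vectors. By (\ref{taylor}), the $x$ above $(\gamma,c)$ form an affine space of constant dimension, which varies continuously. Hence $T$ is locally an open subset of an affine bundle over an affine bundle over $R_i$. This provides the bundle of balls.
\end{proof}

\section{Smith theory and a truncation estimate}\label{sec:smith}

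Call a rational $1$-form \emph{positive} if its poles in $\CC$, if any, are simple and have positive real residues. This is a closed condition on a continuous family $g(s)ds/P(s)$, with $P$ monic of fixed degree and $g$ of bounded degree. Indeed, the sum of the residues is continuous. So along a convergent sequence of positive forms each residue stays bounded, and the polar parts $\sum\rho_j\,ds/(s-s_j)$ tend to one of the same kind.

Write $B_\pm=B_{I_\pm}$. Let $V^-$ be the space of $x\in\CC[t]^n$ of degree $<2L(|I_-|+1)$, and put
$$
P_c(t)=t^{m-N_-}\prod_{i\in I_-}(t-c_i)^{N_i}.
$$
Let $W^-\subset V^-\times B_-$ be the closed set where $x(0)\in Z$ and $f(x)dt/P_c$ is positive. Put $\cA^-=(\cG_{I_-,1})_{W^-}$, and let $\cK$ be its direct image on $B_-$ with compact supports. Write $\Phi=R\Gamma_c(B_-,\cdot)$.

\begin{prop}\label{trunc}
Let $e$ be the least integer greater than $-2A$. If $\Lambda$ has characteristic zero, then the map $\theta:\Phi(\cK)\to\Phi(\tau_{\ge e}\cK)$ is zero on cohomology.
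\end{prop}

\begin{proof}
The complex $\cK$ is defined over $\ZZ$. After inverting a suitable integer, its cohomology sheaves have free stalks, and the source, target and cokernel of $H^*(\theta)$ are free. It is therefore enough to treat $\Lambda=\FF_\ell$ for all large primes $\ell$. The constructions in Steps 1--3 make sense for any $\Lambda$ and any $\ell\ge1$. We shall also use them with $1$ in place of $\ell$, keeping the same coefficients.

\smallskip\noindent\emph{Step 1. A family of covers.}
Let $\varepsilon\in[0,1]$ and $c\in B_I$. Put $p_i=c_i$ for $i\in I_-$ and $p_i=\varepsilon+c_i$ for $i\in I_+$. Put $t=s^\ell+\varepsilon$, and regard
$$
\omega=\frac{dt}{t^{m-N_-}\prod_{i\in I}(t-p_i)^{N_i}}
$$
as a form on the $s$-line. Let $V_\ell$ be the space of $x\in\CC[s]^n$ of degree $<2\ell L(|I|+2)$. Let $W_\ell\subset V_\ell\times B_I\times[0,1]$ be the closed set where $f(x)\omega$ is positive and $x(s)\in Z$ at every point above $t=0$.

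If $c_i\ne0$, there are $\ell$ distinct points above $t=p_i$. Define $\cG_{i,\ell}$ as in \ref{moving}, using the jets at these points in the parameter $t-p_i$. Put
$$\cA_\ell=\Big(\bigotimes_{i\in I}\cG_{i,\ell}\Big)_{W_\ell}.$$
The group $G=\mu_\ell$ acts by $x(s)\mapsto x(\zeta s)$, and $\cA_\ell$ is equivariant. The fixed points are the polynomials in $t$, so $V_\ell^G=V_1$. A form on the $t$-line is positive if and only if its pullback is positive. Hence $\cA_\ell$ restricts on the fixed locus to $\cA_1^{\otimes\ell}$, with its cyclic action.

Let $B_+^\circ\subset B_+$ be the set where all coordinates are nonzero, and let $\partial B_+$ be its complement. For fixed $\varepsilon$, take $R\Gamma_c$ of $\cA_\ell$ over the product of $V_\ell\times B_-$ with $B_+^\circ$, $B_+$ and $\partial B_+$ respectively. This gives a triangle
\begin{equation}\label{triangle}
\sF^\circ_\ell(\varepsilon)\to\overline\sF_\ell(\varepsilon)\to\sF_\ell(\varepsilon)\xrightarrow{\ \partial\ }\sF^\circ_\ell(\varepsilon)[1].
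\end{equation}

\smallskip\noindent\emph{Step 2. The fibers with $\varepsilon>0$.}
The points $0$ and $p_i$, $i\in I_-$, lie in the closed left half-plane, over which the cover is trivial. The points $\varepsilon$ and $p_i$, $i\in I_+$, lie in the open right half-plane. On each of the $\ell$ sheets over the left half-plane, reduce $x$ modulo $(t\prod_{I_-}(t-c_i))^{2L}$. Also reduce $x$ modulo $(s^\ell\prod_{I_+}(s^\ell-c_i))^{2L}$. This gives an isomorphism
$$V_\ell\cong(V^-)^\ell\times V_\ell^+,$$
where $V_\ell^+$ is the space of $x\in\CC[s]^n$ of degree $<2\ell L(|I_+|+1)$. On $V^+_\ell\times B_+$ put $\cA_\ell^+=(\cG_{I_+,\ell})_{W^+}$, where $W^+$ is defined by the positivity of
$$
f(x)\,d(s^\ell)\Big/\prod_{i\in I_+}(s^\ell-c_i)^{N_i}.
$$

On the support of $\bigotimes\cG_{i,\ell}$, the form $f(x)\omega$ can have poles only above $t=0$ and at $s=0$. When they are simple, its residues there differ from those used in $W^-$ and $W^+$ by two nonzero scalars, which are continuous in $(c,\varepsilon)$. We absorb them by rescaling the factors $V^-$ and $V_\ell^+$. This is possible because $f$ is homogeneous, the $\Theta_i$ are cones, and the parameter space is contractible.

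Thus, over $\varepsilon>0$, the complex $\cA_\ell$ is equivariantly the tensor product of $\ell$ copies of $\cA^-$ and one copy of $\cA^+_\ell$, independently of $\varepsilon$. In particular
\begin{equation}\label{kunneth}
\sF_\ell(1)=\Phi(\cK^{\otimes\ell})\otimes\sQ_\ell,\qquad\sQ_\ell:=R\Gamma_c(V_\ell^+\times\partial B_+,\cA^+_\ell).
\end{equation}
Since the direct images on $[0,1]$ are constant on $(0,1]$, there are equivariant specialization maps ${\rm sp}$ from $\varepsilon=0$ to $\varepsilon=1$, compatible with (\ref{triangle}).

\smallskip\noindent\emph{Step 3. Three bounds on degrees.} We claim that
\begin{align}
\overline\sF_\ell(0)&\ \text{ lies in degrees }\le-2\ell(A+\nu_+),\label{b1}\\
\sF_\ell(0)&\ \text{ lies in degrees }\le-2\ell(A+\nu_+-\sigma)+|I|,\label{b2}\\
\sQ_\ell&\ \text{ lies in degrees }\ge-2\ell(\nu_+-\sigma)-2n-1.\label{b3}
\end{align}

At $\varepsilon=0$ we are in the setting of \ref{moving} with $J=I$. Filter the support by $\delta$. On the part where $\delta>\ell H$ we have $\ord_0\fb(x)\ge\ell(H-\beta_I)$. The jets with $\ord\fb\ge a$ have codimension at least $a\lct(\fb)$, by \cite{Mu}. So by (\ref{HL}) and (\ref{cone}) this part contributes only in degrees $\le-2\ell(A+\nu_+)$, both to $\overline\sF_\ell(0)$ and to $\sF^\circ_\ell(0)$.

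By Lemma \ref{usc}, the rest is built from finitely many pieces as in Lemma \ref{pieces}. Indeed, membership of $W_\ell$ means that $x(0)\in Z$ and
$$
\kappa\cdot N\ge\ell(m+N_+-1),\qquad\text{with $\lambda>0$ in case of equality.}
$$
As $m-1>N_-$, this forces $\kappa_i>\ell$ for some $i\in I$. By Lemma \ref{pieces}(ii) no piece contributes to $\overline\sF_\ell(0)$, which proves (\ref{b1}).

A piece can contribute to $\sF_\ell^\circ(0)$ only if $\kappa_i\ge\ell$ for all $i\in I_+$ and, by Lemma \ref{pieces}(ii), $\kappa_i\le\ell$ for all $i\in I_-$. Then
$$
\kappa\cdot\nu=\sigma\,\kappa\cdot N+\sum_i\kappa_i\phi_i\ \ge\ \ell\sigma(m+N_+-1)+\ell\sum_{i\in I}\phi_i=\ell(A+\nu_+-\sigma).
$$
Now (\ref{b2}) follows from Lemma \ref{pieces}(i), (\ref{b1}) and (\ref{triangle}).

For (\ref{b3}) we compare $W^+$ with the whole space and with its complement. Over $c\in\partial B_+$, the complex $\cG_{I_+,\ell}$ on all of $V^+_\ell$ has cohomology only in degree $-2\ell\nu_{S(c)}$, by (\ref{cone}). Here $\nu_{S(c)}\le\nu_+-\sigma$, because $S(c)\ne I_+$ and $\nu_i\ge\sigma N_i\ge\sigma$ for $i\in I_+$.

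The complement of $W^+$ in the support is built from pieces with $\kappa\cdot N\le\ell(N_+-1)$. Lemma \ref{pieces} applies to them, by (\ref{HL}). Suppose that $\kappa_i>\ell$ for some $i\in I_+$. The piece is then empty wherever all $c_j$ with $j\ne i$ are nonzero, since otherwise $\kappa\cdot N>\ell N_+$. The rest of $\partial B_+$ is a union of full rays in the direction $R_i$. So the piece contributes nothing, by Lemma \ref{pieces}(ii). For the remaining pieces,
$$
\kappa\cdot\nu\le\ell\sigma(N_+-1)+\ell\sum_{i\in I_+}\phi_i=\ell(\nu_+-\sigma).
$$
The lower bound in Lemma \ref{pieces}(i) now gives (\ref{b3}).

\smallskip\noindent\emph{Step 4. Localization.}
Let $\ell$ be an odd prime with $\ell(e+2A)>|I|+2n+1$, and let $\Lambda=\FF_\ell$. By (\ref{b2}) and (\ref{b3}), the source of the composite
\begin{equation}\label{zero}
\sF_\ell(0)\xrightarrow{\rm sp}\Phi(\cK^{\otimes\ell})\otimes\sQ_\ell\to\Phi\big((\tau_{\ge e}\cK)^{\otimes\ell}\big)\otimes\sQ_\ell
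\end{equation}
lies in degrees strictly below those of its target. So (\ref{zero}) is zero in $D^b(\Lambda[G])$.

Pass to the Tate category, the quotient of $D^b(\Lambda[G])$ by the tensor ideal of perfect complexes. We use Smith's localization theorem in the following form \cite[Section 4]{Tr}: for a $G$-equivariant constructible complex, restriction to the fixed locus induces an isomorphism on $R\Gamma_c$ in the Tate category. (The free locus contributes a perfect complex.)

Apply this to $\cA_\ell$, and to the $\ell$-th external power of $\cA_1$ relative to $[0,1]$. Both restrict to $\cA_1^{\otimes\ell}$ on the same fixed locus. We obtain isomorphisms
$$\sF_\ell(\varepsilon)\cong\sF_1(\varepsilon)^{\otimes\ell}$$
in the Tate category, compatible with specialization. At $\varepsilon=1$, under (\ref{kunneth}), this isomorphism is the tensor product of two others. One is $\sQ_\ell\cong\sQ_1^{\otimes\ell}$. The other is $\Phi(\cK^{\otimes\ell})\cong\Phi(\cK)^{\otimes\ell}$, given by restriction to the diagonal of $B_-^\ell$, and it is natural in $\cK$. Therefore (\ref{zero}) is identified with the $\ell$-th tensor power of
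\begin{equation}\label{zero1}
(\theta\otimes1)\circ{\rm sp}:\ \sF_1(0)\to\Phi(\tau_{\ge e}\cK)\otimes\sQ_1.
\end{equation}
If (\ref{zero1}) were nonzero on cohomology, the identity of some $\Lambda[a]$ would factor through it. Its $\ell$-th tensor power could then not vanish in the Tate category, where $\Lambda\neq0$. So (\ref{zero1}) is zero.

\smallskip\noindent\emph{Step 5. Removing the auxiliary factor.}
Consider the family with $1$ in place of $\ell$. Over $B_+^\circ$, the points $p_i$ with $i\in I_+$ are distinct and lie in the open right half-plane for all $\varepsilon\in[0,1]$, and $\omega$ has no further pole there. Splitting off their jets and rescaling as in Step 2, we find that
$$\sF_1^\circ(\varepsilon)=\Phi(\cK)[2\nu_+-|I_+|]$$
is constant on all of $[0,1]$. At $\varepsilon=1$, the map $\partial$ of (\ref{triangle}) has the form $1\otimes\partial'$ on $\Phi(\cK)\otimes\sQ_1$, so it commutes with $\theta$. Since $\partial$ also commutes with specialization, the vanishing of (\ref{zero1}) shows that $\theta$ kills the image of $\partial$ at $\varepsilon=0$. By (\ref{b1}), that image contains $H^j(\Phi(\cK))$ for every $j>-2A$. For $j\le-2A$ the target of $H^j(\theta)$ is zero.
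\end{proof}

\section{Galois action and estimation of the finite differences}\label{sec:galois}

The rays $R_i$ are not algebraic. To use Proposition \ref{trunc} we extend $\cK$ to an \'etale complex on an affine space, with no singularities where two moving points collide. Take $\Lambda=\QQ_2$. In the normalization of direct images, and in the definition of $\cD_\Theta$, each shift $[2a]$ is now accompanied by the Tate twist $(a)$. Write $I_-=\{1,\dots,r\}$, and let $\AA_S\subset\AA^r_k$ be the coordinate stratum where $S(c)=S$.

For $S\subset I_-$, consider the vector bundle over $\AA^S$ of jets modulo $\prod_{i\in S}(t-c_i)^{2L}$. Let $\Theta_S$ be the closure of the locus where the $c_i$ are distinct and the jet at each $c_i$ lies in $\Theta_i$. On $\Theta_S$, the polynomial $\prod_{i\in S}(t-c_i)^{N_i}$ divides $f(x)$. Scalar multiplication contracts $\Theta_S$ onto the zero section. By duality, the direct image of $\cD_{\Theta_S}$ on $\AA^S$ with compact supports is therefore the constant complex $\Lambda(\nu_S)[2\nu_S]$. Let $\cD_S$ be the pullback of $\cD_{\Theta_S}$ to $V^-\times\AA^r$.

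\begin{lem}\label{glue}
There is a constructible complex $\cG$ on $V^-\times\AA^r$, defined over $k$, which restricts to $\cD_S$ over each $\AA_S$ and whose analytification restricts to $\cG_{I_-,1}$ over $B_-$.
\end{lem}

\begin{proof}
Let $O_S$ be the open set where $c_i\ne0$ for all $i\in S$, and $c_i\ne c_j$ for all $i\in S$ and $j\notin S$. For $S\subset S'$, the variety $\Theta_{S'}$ is the product $\Theta_S\times\Theta_{S'\setminus S}$ over $O_S$. There the fundamental class of the second factor gives a map $\cD_S\to\cD_{S'}$, and
\begin{equation}\label{ext}
R\cH om(\cD_S,\cD_{S'})=\Lambda_{\Theta_S}\otimes\cD_{S'\setminus S}\quad\text{lies in degrees}\ge0.
\end{equation}

To a chain $S_0\subsetneq\dots\subsetneq S_a$ attach the complex $(\cD_{S_0})_{O_{S_0}\cap\dots\cap O_{S_a}}$. It maps to the complex attached to any nonempty subchain. These maps commute in the homotopy category, because fundamental classes are multiplicative. By (\ref{ext}) the mapping spaces along all arrows are discrete. So the diagram lifts uniquely to the $\infty$-category. Let $\cG$ be its colimit.

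For $c\in\AA_S$, the sets $S'$ with $c\in O_{S'}$ form a poset with largest element $S$. A stalk of $\cG$ above $c$ is computed by a spectral sequence whose rows are the standard complexes $\bigoplus_{S_0\subsetneq\dots\subsetneq S_a}\cH^j(\cD_{S_0})$ of this poset. These rows are resolutions of $\cH^j(\cD_S)$. Hence the chain consisting of $S$ alone identifies $\cG$ with $\cD_S$ over $\AA_S$.

Over $B_-$, the set $O_S$ is given by $c_i\neq0$ for $i\in S$, and on it $\cD_S=\bigotimes_{i\in S}\cD_{\{i\}}$. As a tensor product of pushouts, $\cG_{I_-,1}$ is the colimit of the complexes $(\cD_S)_{O_{S'}}$ over the pairs $S\subset S'$. Formula (\ref{ext}) also holds over $B_-$. By uniqueness, our diagram restricts there to the pullback of this diagram of pairs under $(S_0,\dots,S_a)\mapsto(S_0,S_a)$. The induced map of colimits is an isomorphism over each stratum, by the previous paragraph.
\end{proof}

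\subsection{}\label{phi}
We also need an algebraic form of integration along a ray. Let $\cM$ be a complex on an affine space over a subfield of $\CC$, whose cohomology sheaves are lisse on the coordinate strata. Let ${\rm pr}$ be the projection forgetting one coordinate $\xi$, and let $z\neq0$ belong to the base field. Put $\varphi\cM=R\,{\rm pr}_*(\cM_{\{\xi\ne z\}})$. Then:
\begin{enumerate}
\item[(a)] there is a triangle $\varphi\cM\to\cM|_{\xi=0}\to\cM|_{\xi=z}$, so $\varphi\cM$ is again lisse on the coordinate strata;
\item[(b)] over $\CC$, for any closed ray $R$ from $0$, there is a functorial isomorphism $\varphi\cM\cong R\,{\rm pr}_!(\cM_{\{\xi\in R\}})$.
\end{enumerate}
Indeed, the stratification is a product. Shrinking the $\xi$-plane to small discs around $0$ gives $R\,{\rm pr}_*\cM=\cM|_{\xi=0}$, and hence (a). Shrinking it to neighborhoods of the segment $[0,z]$ identifies $\varphi\cM$ with the direct image with compact supports along $[0,z)$. The rest of the ray through $z$ contributes nothing. Finally, two rays are compared by restriction from a closed sector that they bound. This gives (b).

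\begin{proof}[Proof of Proposition \ref{key}]
Restrict $\cG$ to the closed subscheme where $x(0)\in Z$ and $P_c$ divides $tf(x)$. On it we have the function $\xi=(tf(x)/P_c)(0)$. Let $\cN$ be the direct image with compact supports under $(c,\xi)$, a complex on $\AA^r\times\AA^1$. By Lemma \ref{glue} and the K\"unneth formula, its restriction over $\AA_S$ is the family of complexes
\begin{equation}\label{stalk}
R\Gamma_c\Big(X_{m-N_S}\big(\xi\prod_{i\in S}(-c_i)^{N_i}\big)\Big)(\nu_S)[2\nu_S].
\end{equation}
Since $m-N_S\ge2$, rescaling $t$ trivializes the family $X_{m-N_S}(z)$, $z\neq0$, after extracting a root of $z$. So $\cN$ is lisse on the coordinate strata.

Extend scalars to the rational function field $k(z)$, embedded in $\CC$. Apply \ref{phi} to the coordinate $\xi$, with the point $z$, and call the result $\cK'$. Let $\Phi'$ be the composite of the functors of \ref{phi} for the coordinates $c_1,\dots,c_r$, each with the point $-1$. By (b) and Lemma \ref{glue}, $\cK'$ restricts to $\cK$ on $B_-$, and $\Phi'$ becomes $\Phi$ over $\CC$. Proposition \ref{trunc} shows that $H^*(\Phi'\cK')$ is a quotient of $H^*(\Phi'\tau_{<e}\cK')$, as a representation of the Galois group of $k(z)$.

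Let $\cK'_S$ be the stalk of $\cK'$ at the point with $c_i=-1$ for $i\in S$ and $c_i=0$ otherwise. By (a) we conclude:
\begin{enumerate}
\item[(1)] $[\Phi'\cK']=\sum_S(-1)^{|S|}[\cK'_S]$ in the Grothendieck group;
\item[(2)] each composition factor of $H^*(\Phi'\cK')$ occurs in some $H^j(\cK'_S)$ with $j\le-2A$.
\end{enumerate}

There are finitely many composition factors $U$ in all. Each is a local system on $\mathbf G_m$ that becomes geometrically constant on a Kummer cover. Spread them out over $\cO_k[1/M!]$ for large $M$, and define an additive function by
$$
\tr(U)=\sum_{z\in\FF_q^\times}\bar\psi(z)\,{\rm Tr}({\rm Frob}_z\mid U).
$$
If $U$ comes from $k$, then $\tr(U)=-{\rm Tr}({\rm Frob}\mid U)$. So (a), (\ref{stalk}), generic base change, the trace formula and Lemma \ref{denef}(i) give
$$\tr[\cK'_S]=-q^{-\nu_S}E_{m-N_S}.$$

By Deligne's theorem \cite[Th\'eor\`eme 3.3.1]{De}, the cohomology of (\ref{stalk}) in degree $j$ has weights $\le j$. Let $U$ be a composition factor of $H^j(\cK_S')$. By (a) there are two cases. If $U$ occurs in degree $j$ at $\xi=0$, it comes from $k$, and $|\tr(U)|\le q^{j/2}\dim U$. Otherwise $U$ occurs in degree $j-1$ at $\xi=z$. Its trace function is then a combination of boundedly many multiplicative characters, with coefficients $O(q^{(j-1)/2})$. Gauss sums have absolute value at most $q^{1/2}$, so again $\tr(U)=O(q^{j/2})$. Together with (1) and (2), this proves the proposition.
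\end{proof}

\section{The uniform expansion and Igusa's conjecture}

\begin{theorem}\label{main}
Let $f$ be any nonconstant polynomial in $n$ variables over a number field $k$, and let $Z\subset\AA_k^n$ be locally closed. There are constants $C,M,N$ and a finite set $\Sigma\subset\QQ_{>0}$ with the following property. For every $K\in\cC_{k,M}$ and every $y\in K$ with $m=-v(y)\ge2$,
\begin{equation}\label{expansion}
E^Z_{f,K}(y)=\sum_b\sum_{\sigma\in\Sigma}\sum_{j=0}^{n-1}a_{b,\sigma,j}(y)\,\psi_K(by)\,m^j\,|y|^{-\sigma},
\qquad|a_{b,\sigma,j}(y)|\le C.
\end{equation}
Here $b$ runs over the critical values of $f$ in $K$. For given $K$ and $\psi_K$, the coefficient $a_{b,\sigma,j}(y)$ depends only on $m\bmod N$ and on the residue of $\varpi^my$. If $f$ is homogeneous and $Z=\AA_k^n$, then (\ref{expansion}) also holds for $m=1$.
\end{theorem}

\begin{proof}
First let $f$ be homogeneous and $Z\subset f^{-1}(0)$ closed. We bound the coefficients of the $P_\sigma$ in (\ref{quasi}). All implied constants are independent of $K$, $\psi_K$ and $u$. Fix $\sigma\in\Sigma$, let $\mathsf T$ be the shift of sequences, $(\mathsf Tg)_m=g_{m+1}$, and put, for $m\ge2$,
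$$
g^\sigma_m=\sum_{\rho\in\Sigma,\ \rho\ge\sigma}P_\rho(m)\,q^{(\sigma-\rho)m},
\qquad h=\prod_{i\in I_-}(1-q^{\phi_i}\mathsf T^{N_i})\,g^\sigma.
$$
By Lemma \ref{denef}(ii), the product over $I_-$ annihilates the analogous terms with $\rho<\sigma$. Hence, in the notation of Proposition \ref{key},
$$
h_{m-N_-}=\pm q^A\sum_{S\subset I_-}(-1)^{|S|}q^{-\nu_S}E_{m-N_S}.
$$
Finitely many applications of that proposition show that $h_2,\dots,h_{N_++1}$ are $O(1)$. Lemma \ref{denef}(ii) also gives $\prod_{i\in I_+}(\mathsf T^{N_i}-q^{-\phi_i})h=0$. So $\sum_{m\ge2}h_mT^{m-2}$ is a polynomial of degree $<N_+$ with bounded coefficients, divided by $\prod_{i\in I_+}(1-q^{-\phi_i}T^{N_i})$. As $\phi_i\ge0$ on $I_+$, we get $h_m=O(m^{|I|})$ uniformly in $m$.

For each $K$ the sequence $g^\sigma$ grows at most polynomially, and $q^{\phi_i}\le2^{\phi_i}<1$ for $i\in I_-$. We may thus invert the operators $1-q^{\phi_i}\mathsf T^{N_i}$ by geometric series, which gives $g_m^\sigma=O(m^{|I|})$. If $\sigma'$ is the next element of $\Sigma$, then $P_\sigma(m)=g_m^\sigma-q^{(\sigma-\sigma')m}g_m^{\sigma'}$; if there is none, then $P_\sigma(m)=g^\sigma_m$. So $P_\sigma(m)=O(m^{|I|})$. Interpolation at $n$ fixed points of each residue class bounds the coefficients of $P_\sigma$.

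Next let $f$ be arbitrary of degree $d$, still with $Z\subset f^{-1}(0)$ closed. Put $F(x,x_0)=x_0^df(x/x_0)$ and $Z'=Z\times\{1\}$. The substitution $x\mapsto x/x_0$ identifies the variety $X_m(z)$ of $(F,Z')$ with the product of that of $(f,Z)$ and $\AA^{m-1}$. By Lemma \ref{denef}(i), $E^{Z'}_{F,K}=q^{-1}E^Z_{f,K}$. To avoid losing this factor $q$, we use instead
$$Z''=\{(x_0x,x_0)\mid x\in Z,\ x_0\ne0\}$$
and replace $d$ by a multiple of $d$, again called $d$, that is divisible by all the $N_i$ of a resolution of $f$. The formula in the proof of Lemma \ref{denef} shows that $E^Z_{f,K}(y)$ is unchanged when $y$ is multiplied by the $d$-th power of a unit. Therefore
$$
E^{Z''}_{F,K}(y)=\int_{\cO_K^\times}E^Z_{f,K}(x_0^dy)\,|dx_0|=(1-q^{-1})\,E^Z_{f,K}(y).
$$
The set $Z''$ is a difference of two closed subvarieties of $F^{-1}(0)$, and the sums are additive in the subvariety. So the homogeneous case, together with the uniqueness of (\ref{quasi}), bounds the coefficients for $(f,Z)$. By additivity the same holds for locally closed $Z\subset f^{-1}(0)$.

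For general $Z$, take $M$ so large that the critical values of $f$ are integral, have distinct reductions, and account for all critical values of the reduction of $f$. By Hensel's lemma, those whose reduction lies in $\FF_q$ belong to $K$. A residue polydisc on which the reduction of $f$ is not critical contributes zero when $m\ge2$. Hence
$$
E^Z_{f,K}(y)=\sum_b\psi_K(by)\,E^{Z\cap f^{-1}(b)}_{f-b,K}(y).
$$
We apply the previous case over the finitely many fields $k(b)$.

Finally, if $f$ is homogeneous of degree $d$, it has no nonzero critical value, and
$$
q^{-n}E_{f,K}(y)=E_{f,K}(\varpi^{-d}y)-E_{f,K}^{\AA^n\setminus\{0\}}(\varpi^{-d}y).
$$
So $E_{f,K}(u\varpi^{-m})$ has an expansion of the form (\ref{quasi}) that is valid for all $m\ge1$. By uniqueness it is the expansion found for $m\ge2$.
\end{proof}

For each of the finitely many primes $p\le M$, the coefficients in (\ref{intro}) take finitely many values. The bound announced in the introduction therefore holds for all $p$.

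\begin{cor}\label{cor}
Let $f$ and $Z$ be as in Theorem \ref{main}, and let $\sigma_0$ be real. There are $C$ and $M$ such that the following hold for all $K\in\cC_{k,M}$ and all $y$ with $m=-v(y)\ge2$.
\begin{enumerate}
\item[(i)] The sum $E^Z_{f,K}(y)$ differs from the terms of (\ref{expansion}) with $\sigma<\sigma_0$ by at most $C\,m^{n-1}|y|^{-\sigma_0}$.
\item[(ii)] Let $j\ge0$ be an integer. If $E^Z_{f,K}(y)=O(m^j|y|^{-\sigma_0})$ as $|y|\to\infty$ in the given field $K$, then $|E^Z_{f,K}(y)|\le C\,m^j|y|^{-\sigma_0}$.
\item[(iii)] $|E^Z_{f,K}(y)|\le C\,m^{n-1}|y|^{\alpha_f}$.
\end{enumerate}
If $f$ is homogeneous and $Z=\AA^n_k$, the case $m=1$ is included.
\end{cor}

\begin{proof}
Part (i) is immediate. For (ii), average $\psi_K(-by)E^Z_{f,K}(y)$ over a coset of $1+\varpi\cO_K$. For $m\ge2$ this isolates the terms belonging to $b$, because distinct critical values differ by units. The hypothesis therefore forces $a_{b,\sigma,j'}=0$ when $\sigma<\sigma_0$, and when $\sigma=\sigma_0$ and $j'>j$. For $\sigma>\sigma_0$, the quantity $m^{n-1}q^{(\sigma_0-\sigma)m}$ is bounded independently of $q$ and $m$. This gives (ii). In the same way, (\ref{alphas}) forces all coefficients with $\sigma<-\alpha_f$ to vanish, which gives (iii).
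\end{proof}

Part (iii) is Conjecture \ref{conj}. Together with (\ref{alphas}) and Igusa's bound at each of the finitely many small primes, it gives the original conjecture with exponent $\alpha(\pi)$. In \cite[Section 8]{Cl}, the flaw of $f$ is defined as the infimum of the $\beta\ge0$ for which the bound in (iii) holds with $q^\beta$ in place of $C$, for large residue characteristic and large $m$. It is thus zero whenever $\alpha_f>-\infty$.

\section{Sharpness and remaining questions}

The bound in Theorem \ref{main} cannot be improved in general, even for the coefficients that are not dominant.

\begin{example}
Let $f=x^2(x-1)^3$ and $Z=\{0,1\}$. In residue characteristic $>3$, and for $m$ divisible by $6$,
$$E^Z_{f,K}(y)=|y|^{-1/3}+|y|^{-1/2}.$$
Both coefficients equal $1$.
\end{example}

The condition $m\ge2$ is also needed for general $f$. The polynomial $x_1^2x_2-x_1$ of \cite[Example 7.2]{Cl} has no critical point, so the right side of (\ref{expansion}) is empty, but its sum modulo $p$ is not zero.

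Two matters are not addressed here. Our constants depend on $f$ and $Z$ through a resolution and through generic base change, and we have not made them explicit. Also, at the finitely many excluded primes we do not compare the exponents that occur in (\ref{intro}) with $\alpha_f$.

\end{document}
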